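\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\br}[1]{\langle#1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}

\begin{document}

\title[Sharp Gevrey index and lifespan for 3D Prandtl equations]{Sharp Gevrey index and sharp lifespan for 3D Prandtl equations without structural assumption}
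\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Gevrey-2 data of size $\eps$ generate solutions of the three dimensional Prandtl system up to time $\exp(c\eps^{-1/2})$, and that this lifespan is optimal. We also prove that the index 2 is optimal for the nonlinear system: there is a datum, belonging to every Gevrey class of index larger than 2, for which no regular solution exists on any time interval. The proofs use self-similar variables, in which a non-monotone shear flow is steady and has exact unstable modes.
\end{abstract}

\maketitle

\section{Introduction and main results}

The Prandtl system describes a slightly viscous fluid in the thin layer next to a no-slip wall. It is parabolic in the normal direction only, and its normal velocity costs one tangential derivative. For monotone two dimensional flows this loss can be removed \cite{OS,AWXY,MW}. For general flows it has to be paid for with regularity of the data, either analytic \cite{SC} or Gevrey \cite{GM,LY}. Local well-posedness at the Gevrey index 2, with no structural assumption, is due to Dietert and G\'erard-Varet \cite{DG} in two dimensions and to Li, Masmoudi and Yang \cite{LMY} in three.

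The purpose of this paper is to determine how long the Gevrey-2 solutions of \cite{LMY} live, and whether 2 is a true barrier for the nonlinear system. As in \cite{LMY} the outer flow is zero. For $x\in\R^d$, $z>0$ and a tangential velocity $u$ with values in $\R^d$, the system is
\begin{equation}\label{P}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+w\partial_zu=\partial_z^2u,\qquad w=-\int_0^z\dv u\,d\tilde z,\\
&u|_{z=0}=0,\qquad \lim_{z\to\infty}u=0,\qquad u|_{t=0}=u_0 .
\end{aligned}\right.
\end{equation}
The operators $\nabla$, $\dv$, $\Delta$ act on $x$. The three dimensional system is $d=2$, and we allow $d=1$ as well.

For analytic data of size $\eps$, the lifespan bound $\eps^{-4/3}$ of \cite{ZZ} was improved to $\exp(\eps^{-1}/\log\eps^{-1})$ by Ignatova and Vicol \cite{IV}; see \cite{LZ} for three dimensions. For three dimensional Gevrey-2 data, the best bound known to us is that of Pan and Xu \cite{PX}. They obtain $c_M\eps^{-M}$ for every $M$, assuming Gaussian decay in $z$, and leave almost global existence open. Blow-up for large data goes back to E and Engquist \cite{EE}. The global results stated in \cite{PZ,WWZ} are discussed in Remark \ref{rem:global}.

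The evidence for the optimality of the index 2 is the growth rate $\sqrt k$ at frequency $k$, found by Cowley, Hocking and Tutty \cite{CHT} and proved for approximate modes by G\'erard-Varet and Dormy \cite{GD}; see also \cite{LWY}. At the nonlinear level it is known to exclude a Lipschitz flow in Sobolev spaces \cite{GVN,GN}. For the linearization around a shear solution of \eqref{P}, De Anna and Kortum \cite{DK} recently proved nonexistence for some Gevrey-4 data. We know of no earlier result that reaches every index above 2 around such a solution, nor of a nonexistence result in Gevrey classes for the nonlinear system.

\smallskip
\noindent{\bf Notations.} Let $\br z=(1+|z|^2)^{1/2}$ and fix $\ell>1/2$. The space $H^j_\ell$ consists of the functions on $\R_+$ with $\br z^\ell\partial_z^if\in L^2$ for $i\le j$, and $L^2_\ell=H^0_\ell$. Its subspace $H^1_{0,\ell}$ is defined by $f(0)=0$. A hat denotes the Fourier transform in $x$.

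\begin{definition}
For $\rho>0$ and $\sigma\ge1$, $Y_{\rho,\sigma}$ is the space of $u$ with $u|_{z=0}=0$ and
\[
|u|_{\rho,\sigma}^2=\int_{\R^d}e^{2\rho\br\xi^{1/\sigma}}\norm{\hat u(\xi)}_{H^2_\ell}^2\,d\xi<\infty .
\]
\end{definition}

Every datum admitted in \cite{LMY} lies in some $Y_{\rho,\sigma}$. We use two normal derivatives instead of five, and no compatibility condition other than $u_0|_{z=0}=0$. We do not track higher normal derivatives of the solution.

\begin{theorem}\label{thm1}
Let $1\le\sigma\le2$, $\rho_0>0$ and $u_0\in Y_{2\rho_0,\sigma}$.
\begin{enumerate}[\rm(i)]
\item For some $T>0$, \eqref{P} has a solution $u\in L^\infty([0,T];Y_{\rho_0,\sigma})$. On any interval $[0,T]$ there is at most one solution in $\bigcup_{\rho>0}L^\infty([0,T];Y_{\rho,2})$.
\item If $\ell>3/2$ and $|u_0|_{2\rho_0,\sigma}\le\eps\le1$, one can take
\[
T=\exp\big(c\,\eps^{-1/\sigma}\big)-1,
\]
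and $\norm{u(t)}_{L^\infty}\le C\eps/(1+t)$ on $[0,T]$. Here $c,C>0$ depend only on $\rho_0,\sigma,\ell$.
\end{enumerate}
\end{theorem}

The lifespan of $u_0$ is the supremum of the $T$ for which there is a solution in $L^\infty([0,T];Y_{\rho,\sigma})$ with some $\rho>0$. Let $T_\sigma(\eps)$ be the infimum of the lifespans over $|u_0|_{2\rho_0,\sigma}\le\eps$.

\begin{theorem}\label{thm2}
Let $\ell>3/2$, $\rho_0>0$, and let $\eps$ be small.
\begin{enumerate}[\rm(i)]
\item If $d=2$, then $c\,\eps^{-1/2}\le\log T_2(\eps)\le C\eps^{-1/2}$.
\item For $1\le\sigma\le2$ we have $\log T_\sigma(\eps)\le C\eps^{-1}$. In particular $c\,\eps^{-1}\le\log T_1(\eps)\le C\eps^{-1}$.
\item If $d=2$ and $1<\sigma<2$, there is a datum with $|u_0|_{2\rho_0,\sigma}\le\eps$ whose solution, by the time $\exp(C\eps^{-1/\sigma})$, has either ceased to exist or reached $\norm{\nabla u}_{L^\infty_xL^2_z}\ge1$.
\end{enumerate}
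\end{theorem}

\begin{theorem}\label{thm3}
Let $d\in\{1,2\}$ and $\ell>1/2$. There are an integer $N_0=N_0(\ell)$ and a smooth datum
\[
u_0\in\bigcap_{\sigma>2}\ \bigcap_{\rho>0}Y_{\rho,\sigma}
\]
such that \eqref{P} has no solution in $L^\infty([0,T];H^{N_0}(\R^d;H^2_\ell))$ for any $T>0$. The datum is compactly supported in $x$, and can be taken arbitrarily small in any one of these spaces $Y_{\rho,\sigma}$.
\end{theorem}

\begin{remark}
The datum in Theorem \ref{thm3} has the same Gevrey regularity with any number of normal derivatives and any polynomial weight. The obstruction is located in $|x|\le1$, where the compatibility conditions of all orders hold. Thus the main theorem of \cite{LMY} fails for every $\sigma>2$.

One question remains open. For $1<\sigma<2$, the exponent $1/\sigma$ is shown to be sharp for the time during which solutions stay small, but we do not prove that they break down on that time scale.
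\end{remark}

\begin{remark}\label{rem:global}
For $d=1$, global existence for small data with $\int_0^\infty u_0\,dz=0$ is stated in \cite{PZ} (analytic data) and \cite{WWZ} (Gevrey-2 data). The data used for Theorem \ref{thm2}(ii) can be chosen with this property and with compact support in $z$. Our result is therefore incompatible with those statements, read as statements about \eqref{P}. The arguments there use a stream function that vanishes both at $z=0$ and at $z=\infty$ for all times. However, \eqref{P} gives
\[
\partial_t\int_0^\infty u\,dz=-\partial_zu|_{z=0}-\partial_x\int_0^\infty u^2\,dz,
\]
so the zero mean condition is not propagated. The proof of Theorem \ref{thm2}(ii) is short and does not use Sections \ref{sec:lin} and \ref{sec:near}.
\end{remark}

Sections \ref{sec:ap} and \ref{sec:est} contain the a priori estimate. Sections \ref{sec:lin} and \ref{sec:near} treat the linear and the nonlinear problem near a self-similar shear flow. The three theorems are proved in Section \ref{sec:proof}.

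\section{A priori estimate}\label{sec:ap}

\subsection{Methodology and a toy model}
Set
\begin{equation}\label{ss}
s=\log(1+t),\qquad \eta=\frac z{\sqrt{1+t}},\qquad u=\eps e^{-s}U(s,x,\eta).
\end{equation}
With $A=\partial_\eta^2+\frac\eta2\partial_\eta$ and $W=-\int_0^\eta\dv U$, the system becomes autonomous:
\begin{equation}\label{PU}
\partial_sU+\eps(U\cdot\nabla U+W\partial_\eta U)=(A+1)U .
\end{equation}
The function
\[
\Phi(\eta)=\sqrt{e/2}\;\eta\,e^{-\eta^2/4}
\]
satisfies $(A+1)\Phi=0$, so it is a steady shear flow. It has a single critical point, with $\Phi(\sqrt2)=1$ and $\Phi''(\sqrt2)=-1$, and $|\Phi''|\le2$.

At frequency $\xi$, the auxiliary functions introduced below behave like solutions of
\[
\partial_s\gamma=i\sqrt\eps\,\xi\lambda,\qquad \partial_s\lambda=-2\sqrt\eps\,\gamma .
\]
This model grows at the rate $\sqrt{\eps|\xi|}$, which exhausts a Gevrey-2 weight when $s$ is of order $\eps^{-1/2}$. To reach that time we must lose almost nothing at the frequencies $|\xi|<1/\eps$, where $A+1$ is only neutrally stable. To show that one cannot go further we need exact unstable modes, and these are available because $\Phi$ is steady.

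\subsection{Auxiliary functions and statement of the a priori estimate}
Let $\theta=1/\sigma\in[1/2,1]$. For $\nu>0$ we regularize \eqref{PU} as
\begin{equation}\label{reg}
\cL U=U,\qquad U|_{\eta=0}=0,\qquad \cL=\partial_s+\eps(U\cdot\nabla+W\partial_\eta)-A-\nu\Delta .
\end{equation}
Put $\Omega=\partial_\eta U$. For $1\le i\le d$ let $\Gamma_i$ solve the linear problem
\begin{equation}\label{G1}
\cL\Gamma_i=\sqrt\eps\,\partial_i\dv U-\eps\,\Omega\cdot\nabla F_i+\eps\,\Gamma_i\dv U,\qquad F_i=\int_0^\eta\Gamma_i ,
\end{equation}
with $\Gamma_i|_{s=0}=0$ and $\partial_\eta\Gamma_i|_{\eta=0}=0$, and define
\begin{equation}\label{Ldef}
\Lambda_i=\partial_iU-\sqrt\eps\,F_i\,\Omega .
\end{equation}
These are the auxiliary functions of \cite{LMY}, which build on \cite{DG}, written in the variables \eqref{ss}. A factor $\sqrt\eps$ was used for a similar purpose in \cite{WWZ,PX}.

Integrating \eqref{G1} from $0$ to $\eta$ gives $(\cL+\frac12)F_i=-\sqrt\eps\,\partial_iW$. Differentiating \eqref{reg} gives $\cL\Omega=\frac32\Omega+\eps\,\Xi$, where $\Xi=\Omega\dv U-\Omega\cdot\nabla U$. Hence $\partial_iW$ cancels in the equation for $\Lambda_i$, and
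\begin{align}
\cL\Gamma_i&=\sqrt\eps\dv\Lambda_i+\eps\,\partial_\eta(F_i\dv U),\label{G2}\\
\cL\Lambda_i&=\Lambda_i+2\sqrt\eps\,\Gamma_i\partial_\eta\Omega-\eps\,\partial_iU\cdot\nabla U-\eps^{3/2}F_i\Xi+2\nu\sqrt\eps\,\nabla F_i\cdot\nabla\Omega,\label{L2}
\end{align}
with $\Lambda_i|_{\eta=0}=0$. We usually drop the index $i$.

The radius is
\[
\rho(s)=\tfrac32\rho_0-K\eps^\theta(s+2\sqrt s),\qquad\text{so that}\qquad \rho'=-K\eps^\theta h,\quad h=1+s^{-1/2}.
\]
We take $K(c+2\sqrt c)\le\rho_0/2$, so that $\rho(s)\ge\rho_0$ for $s\le c\eps^{-\theta}$. For a space $Y$ of functions of $\eta$ let
\[
\norm f_{r,Y}=\big\Vert M_r(\xi)\norm{\hat f(\xi)}_Y\big\Vert_{L^2_\xi},\qquad M_r(\xi)=\br\xi^re^{\rho(s)\br\xi^\theta}.
\]
We write $\norm f_{r,j}$ if $Y=H^j_\ell$, $\norm f_{r,\infty}$ if $Y=L^\infty$, and $\norm f_r=\norm f_{r,0}$. The energy is
\[
E=\norm U_6^2+\norm\Lambda_6^2+\norm\Gamma_{11/2}^2 .
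\]

\begin{assumption}\label{ass}
We have $0<\eps\le1$, with $\eps=1$ if $\ell\le3/2$, and $|U(0)|_{2\rho_0,\sigma}\le B_0$. Moreover $\nu\le c\eps^4$ and $S\le c\eps^{-\theta}$. On $[0,S]$, $U$ and $\Gamma$ are the regular solutions of \eqref{reg} and \eqref{G1} constructed in Section \ref{sec:proof}, and $E\le C_*$.
\end{assumption}

\begin{theorem}[A priori estimate]\label{thm:ap}
There is $C_1=C_1(\rho_0,\sigma,\ell)$ with the following property. Given $B_0$ and $C_*$, there are $K,c,C$, independent of $\eps$ and $\nu$, such that Assumption \ref{ass} implies
\[
E\le C_1B_0^2,\qquad \norm U_{4,2}\le C\qquad\text{on }[0,S].
\]
\end{theorem}

\section{Estimates on $U$, $\Lambda$ and $\Gamma$}\label{sec:est}

In this section $C$ may depend on $B_0,C_*,\rho_0,\sigma,\ell$, but not on $K,c,\eps,\nu$. Equations involving $A$ are understood in the mild sense. Energy inequalities for them are justified by smoothing and truncating the datum and the source of the linear heat equation.

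Since $\ell>1/2$, we have $\norm{\int_0^\eta f}_{r,\infty}\le C\norm f_r$, and also $\norm f_{r,\infty}\le C\norm f_{r,1}$. Write $fg=\Pi(f,g)+\Pi(g,f)$, where $\Pi(f,g)$ is the part in which $f$ has the larger frequency. If multiplication maps $Y_1\times Y_2$ to $Y$, then subadditivity of $\br\xi^\theta$ and Young's inequality give
\begin{equation}\label{prod}
\norm{\Pi(f,g)}_{r,Y}\le C\norm f_{r,Y_1}\norm g_{2,Y_2},\qquad r\ge0 .
\end{equation}
For the transport term we have, if $r\ge0$,
\begin{equation}\label{tr}
\big|\big(M_r(U\cdot\nabla V),M_rV\big)\big|\le C\norm U_{3,\infty}\norm V_{r+\theta/2}^2+C\norm U_{r,\infty}\norm V_3\norm V_r .
\end{equation}
Indeed, $U\cdot\nabla M_rV$ is handled by integration by parts. The commutator has the symbol $(M_r(\xi)-M_r(\xi'))\xi'$, which is bounded by
\[
C|\xi-\xi'|e^{\rho\br{\xi-\xi'}^\theta}\br{\xi'}^\theta M_r(\xi')\quad\text{or}\quad CM_r(\xi-\xi')\br{\xi'}e^{\rho\br{\xi'}^\theta},
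\]
according as $|\xi-\xi'|\le|\xi'|/2$ or not.

We equip $L^2_\ell$ with the inner product $\br{f,g}=\int\varpi f\bar g$, where $\varpi=(1+\eta^2/R_0^2)^\ell$. Under the Dirichlet or the Neumann condition, and for $R_0$ large,
\begin{equation}\label{diss}
\re\br{Af,f}=-\norm{f'}^2+\int\big(\tfrac12\varpi''-\tfrac14(\eta\varpi)'\big)|f|^2\le-\norm{f'}^2-\tfrac18\norm f^2 .
\end{equation}
Let $H^{-1}_\ell=\{g_1+g_2':g_1,g_2\in L^2_\ell\}$ be the dual of $H^1_{0,\ell}$. Multiplication maps $H^{-1}_\ell\times H^1_\ell$ to $H^{-1}_\ell$. The next lemma is in the spirit of \cite{GR}.

\begin{lemma}\label{lem:neutral}
Let $\ell>3/2$, $\alpha(f)=\int\eta f/\int\eta\Phi$ and $f^\perp=f-\alpha(f)\Phi$. There is an equivalent inner product $\br{\cdot,\cdot}_*$ on $L^2_\ell$ such that, when $f(0)=0$,
\[
\re\br{(A+1)f,f}_*\le-\tfrac12\norm{\partial_\eta f^\perp}^2,\qquad |\br{g,f}_*|\le C\norm g_{H^{-1}_\ell}\norm f_{H^1_\ell}.
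\]
\end{lemma}

\begin{proof}
Extend functions to $\R$ as odd functions. Fix $0<\iota<\min(\ell-\frac32,1)$ and put $a=(3+\iota)/2$. The Fourier transform of $f^\perp$ lies in $H^\ell\subset C^{1,\iota}$, and it vanishes at $0$ together with its derivative. Hence $\norm{f^\perp}_{\dot H^{-a}}\le C\norm f$. In the same way $\norm{g^\perp}_{\dot H^{-a}}\le C\norm g_{H^{-1}_\ell}$. Define
\[
\br{f,g}_*=\alpha(f)\overline{\alpha(g)}+\br{f^\perp,g^\perp}+C_2\br{f^\perp,g^\perp}_{\dot H^{-a}} .
\]
The second inequality is now clear.

For the first, note that $\alpha((A+1)f)=0$ and $(A+1)\Phi=0$, so we may assume $f=f^\perp$. By scaling,
\[
\re\br{(A+1)f,f}_{\dot H^{-a}}\le\big(\tfrac34-\tfrac a2\big)\norm f_{\dot H^{-a}}^2=-\tfrac\iota4\norm f^2_{\dot H^{-a}} .
\]
Since $\ell>3/2$, the function $\varpi+\frac12\varpi''-\frac14(\eta\varpi)'$ is negative at infinity. Thus \eqref{diss} and interpolation give
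\[
\re\br{(A+1)f,f}\le-\norm{f'}^2+C\norm f_{L^2}^2\le-\tfrac12\norm{f'}^2+C\norm f_{\dot H^{-a}}^2 .
\]
It remains to take $C_2$ large.
\end{proof}

\begin{lemma}[Normal derivatives]\label{lem:low}
Let $\varsigma=\eps\min(1,S)^{1/2}$, so that $\varsigma\le\min(\eps,\sqrt c)$. If $c$ is small, then on $[0,S]$
\[
\norm U_{5,1}+\norm U_{4,2}+\norm\Lambda_{4,1}+\norm\Gamma_{4,1}\le C,\qquad \norm{\partial_\eta\Omega}_{4,\infty}\le C\sqrt h,\qquad \sqrt\eps\norm\Gamma_{4,1}\le C\varsigma .
\]
\end{lemma}

\begin{proof}
The semigroup $e^{sA}$ is a rescaled heat semigroup. For $s\le1$, the Dirichlet semigroup maps $L^2_\ell\to H^1_{0,\ell}$ and $H^1_{0,\ell}\to H^2_\ell$ with norm $Cs^{-1/2}$. It is bounded on $H^1_{0,\ell}$ and on $H^2_\ell\cap H^1_{0,\ell}$. On these two spaces $\partial_\eta^2e^{sA}$ maps to $L^\infty$, with norms $Cs^{-3/4}$ and $Cs^{-1/4}$ respectively.

The source $G=U\cdot\nabla U+W\Omega$ vanishes at $\eta=0$, and by \eqref{prod}
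\[
\norm G_5\le C\norm U_6\norm U_{5,1},\qquad \norm G_{4,1}\le C\norm U_{5,1}\norm U_{4,2}.
\]
Apply Duhamel's formula from the time $\max(s-1,0)$, recalling that $\rho$ decreases. It gives $\norm U_{5,1}\le C+C\varsigma\sup\norm U_{5,1}$, so $\norm U_{5,1}\le C$. The same argument then bounds $\norm U_{4,2}$. A third application gives $\norm{\partial_\eta\Omega}_{4,\infty}\le C(1+s^{-1/4})$.

The Neumann semigroup maps $L^2_\ell\to H^1_\ell$ with norm $C(1+s^{-1/2})e^{-s/8}$ for all $s>0$, by \eqref{diss}. From \eqref{G1},
\[
\norm{(\partial_s-A-\nu\Delta)\Gamma}_4\le C\sqrt\eps+C\eps\norm\Gamma_{4,1}.
\]
Since $\Gamma(0)=0$, we obtain $\sup\norm\Gamma_{4,1}\le C\min(1,S)^{1/2}(\sqrt\eps+\eps\sup\norm\Gamma_{4,1})$. This proves both bounds on $\Gamma$, and the bound on $\Lambda$ follows from \eqref{Ldef}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ap}]
Call $\xi$ low if $\eps\br\xi<1$. There are no low frequencies when $\eps=1$. Define $\widetilde E$ like $E$, but use $\br{\cdot,\cdot}_*$ for $U$ and $\Lambda$ at low frequencies. Then $\widetilde E$ and $E$ are equivalent, with constants depending only on $\ell$. Let $f^\flat$ equal $f^\perp$ at low frequencies and $f$ at the others, and put
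\begin{align*}
D&=\norm{\partial_\eta(U^\flat,\Lambda^\flat)}_6^2+\norm\Gamma_{11/2,1}^2,\qquad D_\nu=\nu\norm{\nabla(U,\Lambda)}_6^2+\nu\norm{\nabla\Gamma}_{11/2}^2,\\
\cC&=\eps^\theta\big(\norm{(U,\Lambda)}_{6+\theta/2}^2+\norm\Gamma_{11/2+\theta/2}^2\big),\qquad \cR=(D+\cC)^{1/2}.
\end{align*}
Note that $\eps E\le\cC$ and $\norm{(U,\Lambda)}_{6,1}^2\le C(D+E)$. At frequencies that are not low we have $1\le(\eps\br\xi)^\theta$. Hence \eqref{diss} and Lemma \ref{lem:neutral} give
\begin{equation}\label{en}
\tfrac12\widetilde E'+c_0(D+D_\nu+Kh\,\cC)\le\cC+\mathcal N,\qquad c_0=c_0(\ell)>0 .
\end{equation}
Here $\mathcal N$ collects the contributions of the terms of \eqref{reg}, \eqref{G2} and \eqref{L2} that carry a power of $\eps$.

Let $r_*=6-\theta/2\ge11/2$. We claim that
\begin{equation}\label{key}
\sqrt\eps\norm{(U,\Lambda)}_{6,1}+\eps^{(1-\theta)/2}\norm\Gamma_{r_*}+\sqrt\eps\norm{\nabla U}_{r_*}\le C\cR .
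\end{equation}
The first bound is clear. The second follows from $(\eps\br\xi)^{(1-\theta)/2}\le1+(\eps\br\xi)^{\theta/2}$, and this is where $\sigma\le2$ is used. The third follows from the first two, because \eqref{Ldef} and \eqref{prod} give
\[
\norm{\nabla U}_{r_*}\le\norm\Lambda_6+C\sqrt\eps\big(\norm\Gamma_{r_*}+\norm\Omega_6\big).
\]
We now bound $\mathcal N$. In every use of \eqref{prod}, the low frequency factor is controlled by Lemma \ref{lem:low}.

\smallskip
\noindent\emph{Step 1) Sources for $U$ and $\Lambda$.} A source $G$ contributes at most $C\eps^{-\theta/2}\norm G_{r_*}\sqrt\cC$. By \eqref{key}, each of
\[
U\cdot\nabla U,\quad W\Omega,\quad W\partial_\eta\Lambda,\quad \partial_iU\cdot\nabla U,\quad \sqrt\eps F\,\Xi
\]
has $\norm\cdot_{r_*}$ norm at most $C\eps^{-1/2}\cR$. These terms carry a factor $\eps$, so they contribute at most $C\cR\sqrt\cC$.

Split $\Gamma\partial_\eta\Omega$ into its two parts. We have
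\begin{align*}
\eps^{-\theta/2}\norm{\sqrt\eps\,\Pi(\Gamma,\partial_\eta\Omega)}_{r_*}&\le C\eps^{(1-\theta)/2}\norm\Gamma_{r_*}\sqrt h\le C\sqrt h\,\cR,\\
\norm{\sqrt\eps\,\Pi(\partial_\eta\Omega,\Gamma)}_{6,-1}&\le C\norm U_{6,1}\sqrt\eps\norm\Gamma_{2,1}\le C\varsigma\norm U_{6,1}.
\end{align*}
The second part is paired with $\norm\Lambda_{6,1}$. It contributes at most $C\varsigma(D+E)\le C\sqrt c\,D+C\cC$.

The last term of \eqref{L2} contributes at most
\[
C\nu\big(\norm\Gamma_6+\norm U_{6,1}\big)\norm\Lambda_7\le C\nu^{1/4}(D_\nu+D+E)\le Cc^{1/4}(D_\nu+\cR^2).
\]

\smallskip
\noindent\emph{Step 2) Tangential transport.} By \eqref{tr} and \eqref{key}, the terms $\eps U\cdot\nabla\Lambda$ and $\eps U\cdot\nabla\Gamma$ contribute at most $C\cR\sqrt\cC$ in the inner product $\br{\cdot,\cdot}$. At low frequencies $\eps\le\eps^\theta\br\xi^{\theta-1}$. Hence the change to $\br{\cdot,\cdot}_*$ adds at most
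\[
C\eps^\theta\norm{U\cdot\nabla\Lambda}_{5+\theta/2}\norm\Lambda_{6+\theta/2}\le C\cC .
\]

\smallskip
\noindent\emph{Step 3) Sources for $\Gamma$.} The term $\sqrt\eps\dv\Lambda$ contributes at most
\[
C\sqrt\eps\norm\Lambda_{6+\theta/2}\norm\Gamma_{r_*}\le C\cR\sqrt\cC .
\]
The term $\eps W\partial_\eta\Gamma$ contributes at most
\[
C\eps\big(\norm{\nabla U}_{r_*}+\norm\Gamma_{11/2,1}\big)\norm\Gamma_{11/2}\le C\cR\sqrt\cC .
\]
In $\eps\,\partial_\eta(F\dv U)$ we integrate by parts, using $F|_{\eta=0}=0$. Its contribution is at most
\[
C\eps\big(\norm\Gamma_{11/2}+\norm\Gamma_2\norm{\nabla U}_{r_*}\big)\sqrt D\le C\cR\sqrt\cC+C\sqrt c\,\cR^2 .
\]

\smallskip
Altogether $\mathcal N\le C\sqrt h\,\cR\sqrt\cC+Cc^{1/4}(D_\nu+\cR^2)$. Choose $K$ large, and then $c$ small. Then \eqref{en} gives $\widetilde E'\le0$. Since $\Gamma(0)=0$ and $\Lambda(0)=\nabla U(0)$, we conclude that $E\le C_1B_0^2$. The bound on $\norm U_{4,2}$ is in Lemma \ref{lem:low}.
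\end{proof}

\section{Estimate on the linearization around $\Phi$}\label{sec:lin}

In this section and the next, $d=1$, $\eps=1$, and $\norm\cdot$ is the unweighted norm of $L^2(\R_+)$. Put $\Psi=\Phi-1\in[-1,0]$ and $U=\Phi+v(s,x-s,\eta)$. Then \eqref{PU} becomes
\begin{equation}\label{veq}
\partial_sv=Bv+R,\qquad B=A+1+B_1\partial_x,\qquad v|_{\eta=0}=0,
\end{equation}
where
\[
B_1v=-\Psi v+\Phi'\int_0^\eta v,\qquad R=-v\,\partial_xv+\partial_\eta v\int_0^\eta\partial_xv .
\]
The operator $B_1$ is bounded on $L^2$. For $k=\xi+ib\in\mathbb C$ let $B_k=A+1+ikB_1$, and put $\mu_*=(1-i)/2$. Fix an even cutoff $\chi_0\in C_c^\infty(-\frac12,\frac12)$ equal to 1 near 0, and define
\[
y=\xi^{1/4}(\eta-\sqrt2),\qquad \phi_\xi(\eta)=c_\xi\,\xi^{1/8}\chi_0(\eta-\sqrt2)\,e^{-\mu_*y^2/2}.
\]
The constant $c_\xi\to(\mu_*/\pi)^{1/4}$ is chosen so that $\int\phi_\xi^2\,d\eta=1$.

\begin{proposition}\label{prop:lin}
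For all $k\in\mathbb C$ and $s\ge0$,
\begin{equation}\label{crude}
\norm{e^{sB_k}}\le C\br k^{1/2}e^{(3+|b|+2|k|^{1/2})s}.
\end{equation}
On $\Sigma=\{\xi\ge\xi_0,\ |b|\le\sqrt\xi/4\}$, with $\xi_0$ large, there are a holomorphic function $\mu_k$ and a holomorphic family of bounded operators $P_k$ such that
\begin{gather*}
\mu_k=\mu_*\sqrt\xi+O(1),\qquad P_ke^{sB_k}=e^{s\mu_k}P_k,\qquad \norm{P_k}\le\xi^C,\\
\norm{e^{sB_k}-e^{s\mu_k}P_k}\le\xi^{C(1+s)}e^{|b|s}\quad(s\ge0),\qquad \norm{P_\xi\phi_\xi}\ge1 .
\end{gather*}
\end{proposition}

We use the linear form of \eqref{G2} and \eqref{L2}, namely
\begin{equation}\label{sys}
\begin{aligned}
\partial_s\lambda&=(A+1-ik\Psi)\lambda+2\Phi''\gamma,&\lambda|_{\eta=0}&=0,\\
\partial_s\gamma&=(A-ik\Psi)\gamma+ik\lambda,&\partial_\eta\gamma|_{\eta=0}&=0 .
\end{aligned}
\end{equation}
Since $A\Phi'=-\frac32\Phi'$, the function $v=\lambda+\Phi'\int_0^\eta\gamma$ solves $\partial_sv=B_kv$. Thus $e^{sB_k}v_0$ is obtained by solving \eqref{sys} with the datum $(v_0,0)$. The $L^2$ estimate for the pair $(\frac12\max(1,|k|)^{1/2}\lambda,\gamma)$ gives \eqref{crude}.

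Now let $k\in\Sigma$, and put
\[
L=\log\xi,\qquad q=\big(1+\xi\br\eta^3e^{-\eta^2/4}\big)^{1/2},\qquad p=\xi\lambda/q .
\]
Then $|q'/q|\le C\sqrt L$ and $|Aq/q|\le CL$, and both ratios are bounded for $\eta\le2$. The pair $f=(p,\gamma)$ solves $\partial_sf=\cB f$, where
\[
\cB f=(A-ik\Psi)f+\mathcal Mf+\Big(\frac{2q'}qp'+\Big(1+\frac{Aq}q\Big)p,\ 0\Big),\qquad
\mathcal M=\begin{pmatrix}0&2\xi\Phi''/q\\ ikq/\xi&0\end{pmatrix}.
\]
Note that $|\mathcal M|\le Cq$. Locally in $y$, the operator $\xi^{-1/2}\cB$ tends to
\[
\cB_\infty=\partial_y^2+\tfrac i2y^2+\mathcal M_*,\qquad \mathcal M_*=\begin{pmatrix}0&-2/q_*\\ iq_*&0\end{pmatrix},
\]
where $q_*=\lim\xi^{-1/2}q(\sqrt2)>0$.

The eigenvalues of $\partial_y^2+\frac i2y^2$ in $L^2(\R)$ are $-(2n+1)\mu_*$ for $n\ge0$. They are simple, and the eigenfunction for $n=0$ is $e^{-\mu_*y^2/2}$ (see \cite{Dav}). The eigenvalues of $\mathcal M_*$ are $\pm2\mu_*$. Hence $\mu_*$ is the only eigenvalue of $\cB_\infty$ with nonnegative real part.

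Let $e$ and $e^*$ be right and left eigenvectors of $\mathcal M_*$ for $2\mu_*$, with $e^*e=1$. None of their components vanishes. Put
\[
f_0=\phi_\xi e,\qquad l(f)=\int\phi_\xi\,e^*f\,d\eta,\qquad \mu_0=\mu_*\sqrt\xi,\qquad \cB'=\cB-2\mu_0\,f_0\,l .
\]

\begin{lemma}\label{lem:res}
There is $C_0$ such that, for $\xi_0$ large and $\re\mu\ge|b|+C_0L$, the resolvent $\cT=(\mu-\cB')^{-1}$ exists and
\[
\norm{Q^{1/2}\,\cT\,Q^{1/2}}\le C,\qquad Q=q+\re\mu-|b| .
\]
\end{lemma}

\begin{proof}
The resolvent exists for large $\re\mu$. By the method of continuity it suffices to prove $\norm{Q^{1/2}f}\le C\norm{Q^{-1/2}(\mu-\cB')f}$. If this fails, there is a sequence with $\xi\to\infty$, $\norm{Q^{1/2}f}=1$ and $\norm{Q^{-1/2}(\mu-\cB')f}\to0$. Until $C_0$ is fixed at the end of Step 2, the constants do not depend on it.

\smallskip
\noindent\emph{Step 1) The real part.} Pair $(\mu-\cB')f$ with $f$. For $C_0$ large this gives
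\[
\norm{f'}^2+(\re\mu-|b|)\norm f^2\le C\norm{q^{1/2}f}^2+o(1).
\]
Hence $\norm{f'}\le C$ and $\norm{q^{1/2}f}^2\ge c_1>0$. Also $L\norm f^2\le1/C_0$, and $\re\mu\le C\sqrt\xi$ because $q\le C\sqrt\xi$. The derivative of $q^{1/2}|f|^2$ is bounded in $L^1$, so $q^{1/2}|f|^2\le C$.

Call $\int_Iq|f|^2d\eta$ the mass of a set $I$, and measure length by $d\varrho=q^{1/2}d\eta$. Then the mass of any set is at most $C$ times its length.

\smallskip
\noindent\emph{Step 2) Concentration.} Define $\eta_1\le3\sqrt L$ by $q(\eta_1)=\sqrt{C_0}L$. Then $q\ge\sqrt{C_0}L$ on $[0,\eta_1]$, and $[\eta_1,\infty)$ has mass at most $C_0^{-1/2}$.

The function $V=\im\mu+\xi\Psi$ has at most two zeros. Let $0<r<1$, and let $\operatorname{dist}$ denote the $\varrho$-distance to the set formed by these zeros and $\eta_1$. Put $\zeta=\operatorname{sign}V\cdot\min(1,\operatorname{dist}/r)$ on $[0,\eta_1]$, and $\zeta=0$ beyond. Pair the equation with $\zeta f$ and take the imaginary part. Since $|\zeta'|\le q^{1/2}/r$, and $\eta\le3\sqrt L$ on the support of $\zeta$, we obtain
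\[
\int\zeta V|f|^2\,d\eta\le C/r .
\]
The set where $\operatorname{dist}<r$ has length at most $6r$. Therefore the complement in $[0,\eta_1]$ of
\[
\mathcal S=\{\eta\le\eta_1:\ |V|\le r^{-2}q\}
\]
has mass at most $Cr$.

On $\mathcal S$ we have
\[
\frac d{d\varrho}\frac Vq=\xi\Phi'q^{-3/2}+O(r^{-2}).
\]
The modulus of the first term is at least $c|y|$ for $\eta\le2$. For $2\le\eta\le\eta_1$ it is at least $cq^{1/2}/\eta\ge cC_0^{1/4}$. Suppose that $C_0^{1/4}$ is much larger than $r^{-2}$, and consider the two intervals that form $\{\eta\le\eta_1,\ |y|\ge C_0^{1/4}\}$. On each of them the derivative has a fixed sign and modulus at least $cC_0^{1/4}$ at all points of $\mathcal S$. So $\mathcal S$ meets each of them in an interval of length at most $Cr^{-2}C_0^{-1/4}$.

Fix $r$ small and then $C_0$ large. We find that $\mathcal S\cap\{|y|\le C_0^{1/4}\}$ has mass at least $c_1/2$. In particular this set is not empty, and so $|\im\mu|\le C\sqrt\xi$.

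\smallskip
\noindent\emph{Step 3) The limit.} Along a subsequence, $\mu/\sqrt\xi\to\tilde\mu$ with $\re\tilde\mu\ge0$. As a function of $y$, $\xi^{1/8}f$ converges locally uniformly to some $\tilde f\in H^1(\R)$, which is nonzero by Step 2. With $f_{0,\infty}$ and $l_\infty$ denoting the rescaled limits of $f_0$ and $l$,
\[
(\tilde\mu-\cB_\infty)\tilde f+2\mu_*\,l_\infty(\tilde f)\,f_{0,\infty}=0 .
\]
Applying $l_\infty$ gives $(\tilde\mu+\mu_*)l_\infty(\tilde f)=0$, so $l_\infty(\tilde f)=0$. Then $\tilde f$ is an eigenfunction of $\cB_\infty$ whose eigenvalue has nonnegative real part. It is therefore a nonzero multiple of $f_{0,\infty}$, which contradicts $l_\infty(\tilde f)=0$.
\end{proof}

\begin{proof}[Completion of the proof of Proposition \ref{prop:lin}]
Put $g_1=(\cB-\mu_0)f_0$ and $g_2=l\circ(\cB-\mu_0)$. Expand the coefficients of $\cB$ at $\eta=\sqrt2$. The terms of order $\sqrt\xi$ cancel in $g_1$ and $g_2$. The terms of order $\xi^{1/4}$ are multiples of $y^3$, $y$ and $\partial_y$, and they reverse parity. The terms containing $b$ are $O(1)$. Hence
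\[
\norm{g_1}+\norm{g_2}\le C\xi^{1/4},\qquad l(g_1)=O(1).
\]
Both $g_1$ and $g_2$ are supported where $q$ is comparable to $\sqrt\xi$. So Lemma \ref{lem:res} gives $g_2\cT g_1=O(1)$ in the half-plane $\re\mu\ge\omega:=|b|+C_0L$.

From the definition of $\cB'$,
\[
(\mu+\mu_0)\cT f_0=f_0+\cT g_1,\qquad (\mu+\mu_0)\,l\cT=l+g_2\cT .
\]
The formula for a rank one perturbation reads
\[
(\mu-\cB)^{-1}=\cT+\frac{2\mu_0}{\mathfrak d(\mu)}\,\cT f_0\,l\cT,\qquad \mathfrak d=1-2\mu_0\,l\cT f_0=\frac{\mu-\mu_0+O(1)}{\mu+\mu_0}.
\]
By Rouch\'e's theorem, $\mathfrak d$ has exactly one zero in the half-plane. It is simple, and it equals $\mu_k=\mu_0+O(1)$. In the disc $|\mu-\mu_0|\le\sqrt\xi/8$ we have $\norm\cT\le C\xi^{-1/2}$, and Cauchy's estimate applies to the $O(1)$ term. The residue at $\mu_k$ is therefore a rank one projection
\begin{equation}\label{proj}
\mathcal P=f_0\,l+O(\xi^{-1/4}).
\end{equation}
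Outside this disc $|\mathfrak d|\ge c$. By the maximum principle, $(\mu-\cB)^{-1}(1-\mathcal P)$ is bounded by $C\sqrt\xi$ in the whole half-plane.

We pass to the semigroup by the Gearhart--Pr\"uss argument (compare \cite{HS}). The computation of Step 1 gives $\norm{e^{s\cB}}\le e^{\omega_1s}$ with $\omega_1=C\sqrt\xi$. If $\mathcal Pf=0$, the resolvent identity gives
\[
\norm{(\mu-\cB)^{-1}f}\le C\xi\,\norm{(\mu+2\omega_1-\cB)^{-1}f},\qquad \re\mu\ge\omega .
\]
By the Paley--Wiener theorem, $\int_0^\infty e^{-2\omega s}\norm{e^{s\cB}f}^2ds\le C\xi^2\norm f^2$. The norm $\norm{e^{s\cB}f}$ grows at most by a factor $e$ in a time $1/\omega_1$. Hence $\norm{e^{s\cB}f}\le C\xi^{5/4}e^{\omega s}\norm f$.

Let $J(p,\gamma)=qp/\xi+\Phi'\int_0^\eta\gamma$, which is a uniformly bounded map, and set $P_kv=J\mathcal P(\xi v/q,0)$. The bounds on $P_k$ and on $e^{sB_k}-e^{s\mu_k}P_k$ follow. They show that $P_k=\lim_{s\to\infty}e^{-s\mu_k}e^{sB_k}$, whence $P_ke^{sB_k}=e^{s\mu_k}P_k$. The generator of \eqref{sys} is affine in $k$ with a bounded coefficient. So its isolated simple eigenvalue $\mu_k$ and the associated projection are holomorphic, and therefore so is $P_k$.

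Finally, $|l(\xi\phi_\xi/q,0)|\ge c\sqrt\xi$. Also $\norm{Jf_0}\ge c\xi^{-1/8}$, since $|\int\phi_\xi|\ge c\xi^{-1/8}$. By \eqref{proj}, $\norm{P_\xi\phi_\xi}\ge c\xi^{3/8}-C\xi^{1/4}\ge1$.
\end{proof}

\section{Estimate on solutions near $\Phi$}\label{sec:near}

Fix $S>0$, and put
\[
\mathcal Q=[0,S]\times[-17S,17S],\qquad \varphi(s,x)=s+|x|/16 .
\]
Let $\mathcal V(N,M)$ be the set of solutions of \eqref{veq} on $\mathcal Q\times\R_+$ with $\norm{\partial_x^jv(s,x)}_{H^2_\ell}\le M$ for $j\le N$. No condition is imposed on the lateral sides of $\mathcal Q$.

\begin{proposition}\label{prop:non}
There is $N=N(S,\ell)$, the same for all $S\le1$, with the following property. For every $M$ and all $\xi\ge\xi_1(S,\ell,M)$, no $v\in\mathcal V(N,M)$ satisfies
\[
v(0,x)=\delta\re\big(e^{i\xi x}\phi_\xi\big)\quad\text{for }|x|\le17S,\qquad\text{where }\delta=e^{-S\sqrt\xi/32}.
\]
\end{proposition}

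The solutions here have only finite regularity, so no known uniqueness theorem applies to them. We prove a conditional stability estimate instead. The most unstable modes are integrated backward in time and the others forward, as in the uniqueness theory for abstract ill-posed equations \cite{AN}.

\begin{lemma}\label{lem:car}
There is $m=m(S)$, the same for all $S\le1$, such that the following holds for large $\tau$. Let $\tilde v$ be supported in $|x|\le17S$ and solve $\partial_s\tilde v=B\tilde v+H$ on $[0,S]$. Suppose that for $j\le2m$ the norms of $\partial_x^jH$ on $\mathcal Q$, and of $\partial_x^j\tilde v$ at $s=0$ and $s=S$, are at most $\mathcal Ye^{\tau\varphi}$. Then
\[
\norm{\tilde v}\le C\tau^{4m}\,\mathcal Y\,e^{\tau\varphi}\quad\text{on }\mathcal Q .
\]
\end{lemma}

\begin{proof}
We work in the strip $|b|\le\tau/16$. Put
\[
\chi_\tau(k)=\pi^{-1/2}\int_{-\infty}^{(k-4\tau^2)/\tau}e^{-p^2}dp,\qquad a=\frac{\xi-4\tau^2}\tau,\qquad a_\pm=\max(\pm a,0).
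\]
If $\xi\ge\tau^2/16$, then $k\in\Sigma$, and
\[
|\chi_\tau|\le Ce^{-a_-^2},\qquad |1-\chi_\tau|\le Ce^{-a_+^2},\qquad -a_--C\le\re\mu_k-\tau\le a_++C .
\]
For these $k$ and for $|s|\le S$ define
\[
\mathcal G(s,k)=\mathbf 1_{s\ge0}\,e^{sB_k}-\chi_\tau(k)\,e^{s\mu_k}P_k .
\]
For $|\xi|<\tau^2/16$ keep only the first term. For $\xi\le-\tau^2/16$ use complex conjugation and the symmetry $k\mapsto-\bar k$.

By Proposition \ref{prop:lin}, including \eqref{crude} in the middle range,
\[
\norm{\mathcal G(s,k)}\le C_S(\tau^2+|\xi|)^{C(1+S)}e^{\tau s}.
\]
Moreover $\mathcal G$ is holomorphic in $k$, except for jumps of size $O(e^{-\tau^2})$ across $\xi=\pm\tau^2/16$. Choose $2m\ge C(1+S)+2$ and put
\[
\mathcal K(s,x)=\frac1{2\pi}\int_\R e^{ikx}(k^2+\tau^4)^{-m}\mathcal G(s,k)\,dk .
\]
Moving the contour to $b=\pm\tau/16$ gives $\norm{\mathcal K(s,x)}\le Ce^{\tau(s-|x|/16)}$ for $|s|\le S$ and $|x|\le34S$.

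Duhamel's formula and the identity $P_ke^{sB_k}=e^{s\mu_k}P_k$ give, for $0<s<S$,
\[
\tilde v(s)=\mathcal K(s)*\mathcal D\tilde v(0)-\mathcal K(s-S)*\mathcal D\tilde v(S)+\int_0^S\mathcal K(s-s')*\mathcal DH(s')\,ds',
\]
where $\mathcal D=(\tau^4-\partial_x^2)^m$. The lemma follows from $|x'|-|x-x'|\le|x|$.
\end{proof}

For $v\in\mathcal V(N,M)$ define the nonincreasing function
\[
X(\tau)=e^{-\tau S}+\sup_{\mathcal Q}e^{-\tau\varphi}\norm v .
\]
Let $\chi\in C_c^\infty(-17S,17S)$ equal 1 on $[-16S,16S]$. Then $\tilde v=\chi v$ solves the equation of Lemma \ref{lem:car} with $H=\chi R-\chi'B_1v$. Constants may now depend on $S,\ell,N,M$.

\begin{lemma}\label{lem:stab}
There are $N$ and $n_2$, depending only on $m$ and $\ell$, such that the following holds for $v\in\mathcal V(N,M)$.
\begin{enumerate}[\rm(i)]
\item If $v(0)=0$, then $v=0$ on $\{\varphi<S\}$.
\item If $\norm{\partial_x^jv(0,x)}\le\delta_0$ for $j\le2m$ and $|x|\le17S$, and $\delta_0>0$ is small in terms of $S,\ell,M$, then
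\[
X(\tau_*)\le\tau_*^{n_2}\delta_0,\qquad \tau_*=4S^{-1}\log(1/\delta_0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1) A recursive inequality.} Put $\kappa=\frac14(1-\frac1{2\ell})$, $\vartheta=1+\kappa$ and $y_j=\sum_{i\le j}\norm{\partial_x^iv}$. For $g$ bounded in $H^2_\ell$, interpolation gives $\norm g_{L^\infty}+\norm{\eta^{1/2}g'}\le C\norm g^{2\kappa}$. Since $|\int_0^\eta g|\le\eta^{1/2}\norm g$, we get
\begin{equation}\label{Rest}
\norm{\partial_x^jR}\le Cy_{j+1}^{1+2\kappa},\qquad j<N .
\end{equation}

Let $\mathcal X=X(\tau)e^{\tau\varphi}$. At a point where $\mathcal X<1$ we have $\varphi<S$, so $\chi=1$ nearby. Interpolating in $x$ on an interval of length $\tau^{-1}\mathcal X^{1/N}$ gives $y_j\le C\tau^j\mathcal X^{1-j/N}$ at that point. Choose $N$ so large that $(1+2\kappa)(1-\frac{2m+1}N)\ge\vartheta$. Then, for $j\le2m$,
\begin{equation}\label{Hest}
\norm{\partial_x^jH}\le C\tau^{4m+2}\mathcal X^\vartheta\ \text{ on }\mathcal Q,\qquad \norm{\partial_x^j\tilde v}\le C\mathcal X^\vartheta\ \text{ at }s=S .
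\end{equation}
These bounds are trivial where $\mathcal X\ge1$, and this includes $s=S$.

Apply Lemma \ref{lem:car} with $\vartheta\tau$ in place of $\tau$. With $n=8m+2$, it gives
\[
X(\vartheta\tau)\le C\tau^n\big(X(\tau)^\vartheta+\delta_0\big).
\]
Put $n_1=(n+1)/\kappa$, $n_2=n+n_1+1$ and $Z(\tau)=\tau^{n_1}X(\tau)$. For $\tau\ge\tau_0(S,\ell,M)$ we obtain
\begin{equation}\label{rec}
Z(\vartheta\tau)\le\max\big(Z(\tau)^\vartheta,\ (\vartheta\tau)^{n_2}\delta_0\big).
\end{equation}
We also require $N>n_1$.

\smallskip
\noindent\emph{Step 2) Proof of} (i). Let $a_*\in[0,S]$ be the largest number such that $v=0$ on $\{\varphi<a_*\}$, and suppose $a_*<S$. At fixed $x$, the $L^2$ estimate for \eqref{veq} and \eqref{Rest} give $\partial_sy_j\le Cy_{j+1}$ for $j<N$. These $y_j$ vanish at $s=(a_*-|x|/16)_+$. Hence $\norm v\le C(\varphi-a_*)_+^N$, and
\[
X(\tau)\le e^{-\tau S}+C\tau^{-N}e^{-a_*\tau}.
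\]
Since $N>n_1$, there are $\tau_1\ge\tau_0$ and $a>a_*$ with $Z(\tau_1)\le e^{-a\tau_1}$. By \eqref{rec} with $\delta_0=0$, we get $Z(\tau)\le e^{-a\tau}$ along $\tau=\vartheta^j\tau_1$. So $v=0$ on $\{\varphi<a\}$, a contradiction.

\smallskip
\noindent\emph{Step 3) Proof of} (ii). The set $\mathcal V(N,M)$ is compact in $C(\mathcal Q;L^2)$, by the equation and the Arzel\`a--Ascoli theorem. By (i), for each fixed $\tau$ we therefore have $X(\tau)\le(1+M)e^{-\tau S}+o(1)$ as $\delta_0\to0$, uniformly in $v$. So we can fix a large $\tau_1$ such that $Z(\tau_1)\le e^{-S\tau_1/2}$ for all small $\delta_0$.

Let $\tau_j=\vartheta^{j-1}\tau_1$, and let $j_*$ be the first index with $e^{-S\tau_j/2}\le\tau_j^{n_2}\delta_0$. Then $j_*>1$ if $\delta_0$ is small. By \eqref{rec}, $Z(\tau_j)\le e^{-S\tau_j/2}$ for $j<j_*$, and $Z(\tau_{j_*})\le\tau_{j_*}^{n_2}\delta_0$. Minimality of $j_*$ gives $\tau_{j_*}\le2\tau_{j_*-1}\le\tau_*$. The claim follows because $X$ is nonincreasing.
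\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:non}]
Suppose that such a $v$ exists. Apply Lemma \ref{lem:stab}(ii) with $\delta_0=\xi^{2m+1}\delta$. Then $\tau_*\le\sqrt\xi/8$, so $X(\sqrt\xi/8)\le\xi^C\delta$. By \eqref{Hest} and $\vartheta\le2$,
\begin{equation}\label{small}
\norm H\ \text{on }\mathcal Q\quad\text{and}\quad\norm{\tilde v}\ \text{at }s=S\quad\text{are at most}\quad\xi^C\delta^\vartheta e^{\sqrt\xi\,\varphi/4}.
\end{equation}
For $k\in I=[\xi/2,2\xi]$, Duhamel's formula gives
\begin{equation}\label{back}
P_k\hat{\tilde v}(0,k)=e^{-S\mu_k}P_k\hat{\tilde v}(S,k)-\int_0^Se^{-s\mu_k}P_k\hat H(s,k)\,ds .
\end{equation}
Multiply by $\Theta(k)=e^{-(k-\xi)^2/\xi}$ and integrate over $I$.

To estimate the right side, move the contour to $\im k=\pm\sqrt\xi/64$. In the region swept, $\re\mu_k\ge\sqrt\xi/4$. On its vertical sides, $|\Theta|\le Ce^{-\xi/4}$. Hence
\[
\Big\Vert\int_Ie^{-ikx}\Theta(k)e^{-s\mu_k}P_k\,dk\Big\Vert\le\xi^Ce^{-\sqrt\xi\,\varphi/4}\quad\text{on }\mathcal Q .
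\]
By \eqref{small}, the right side contributes at most $\xi^C\delta^\vartheta$.

The left side contributes
\[
\frac\delta2\int_I\Theta(k)P_k\big(\hat\chi(k-\xi)\phi_\xi+\hat\chi(k+\xi)\bar\phi_\xi\big)\,dk=\pi\delta\big(P_\xi\phi_\xi+o(1)\big).
\]
To see this, expand $\Theta P_k$ at $k=\xi$ to a high fixed order. Cauchy's estimates give $\norm{\partial_k^j(\Theta P_k)}\le C_j\xi^{C-j/2}$ on $I$. The function $\hat\chi$ is a Schwartz function with integral $2\pi$, and all its higher moments vanish.

Since $\norm{P_\xi\phi_\xi}\ge1$, we obtain $\delta\le\xi^C\delta^{1+\kappa}$. This is false for large $\xi$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
\emph{Step 1) Existence.} For (i) take $\eps=1$ and $B_0=|u_0|_{2\rho_0,\sigma}$, assuming $u_0\ne0$. For (ii) take $B_0=1$. Put $C_*=2C_1B_0^2$, and take $K,c$ from Theorem \ref{thm:ap}.

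Let $[f]_j=\sum_{i\le j}\norm f_{12+j-i,\,i}$. By \eqref{prod}, the quadratic term $G=U\cdot\nabla U+W\Omega$ satisfies
\[
[G]_1\le C\norm U_{4,2}\,[U]_2,\qquad G|_{\eta=0}=0 .
\]
On functions vanishing at $\eta=0$, the semigroup $e^{s(A+1+\nu\Delta)}$ maps $[\cdot]_1$ to $[\cdot]_2$ with norm $C_\nu s^{-1/2}$ for $s\le1$. A fixed point argument gives a local solution of \eqref{reg} with $[U]_2$ finite and continuous in $s$. By the singular Gronwall inequality it continues as long as $\norm U_{4,2}$ stays bounded. The linear problem \eqref{G1} is solved in the same way on the same interval, with $\norm\Gamma_{10}+\norm\Gamma_{9,1}$ finite and continuous.

Theorem \ref{thm:ap} and a continuity argument now give $\norm U_{4,2}\le C$ on $[0,c\eps^{-\theta}]$, uniformly for small $\nu$. The equation bounds $\partial_sU$ locally in $L^2$. Hence a subsequence converges as $\nu\to0$, locally strongly, to a solution of \eqref{PU} with the same bound. Undoing \eqref{ss} proves the existence statements and the decay estimate.

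\smallskip
\noindent\emph{Step 2) Uniqueness.} Let $u,\tilde u\in L^\infty([0,T];Y_{\rho,2})$ have the same datum. Put $v=u-\tilde u$, $\bar u=(u+\tilde u)/2$ and $\bar\omega=\partial_z\bar u$. Let $w_v$ and $\bar w$ be the normal velocities of $v$ and $\bar u$, and let $\bar L=\partial_t+\bar u\cdot\nabla+\bar w\partial_z-\partial_z^2$. Then
\[
\bar Lv+v\cdot\nabla\bar u+w_v\bar\omega=0 .
\]
The equations show that $\bar L\bar\omega$ is bounded in $L^\infty_xL^2_\ell$. As in Lemma \ref{lem:low}, $\norm{\partial_z\bar\omega}_{L^\infty}\le Ct^{-1/4}$ for $t\le1$.

Solve $\bar Lf=-w_v$ with zero initial and boundary values. To do so, add $-\nu\Delta$ and perform the energy estimate in $\norm\cdot_3$, with $\theta=1/2$, with the weight $\br z^{-\ell}$, and with a radius decreasing at a large constant speed. The tangential transport is controlled by \eqref{tr}, and the normal transport by the dissipation. Letting $\nu\to0$ gives, on a short interval, a solution with $\br z^{-\ell}f$ bounded in a Gevrey-2 space of positive radius. The $L^2$ estimate for the Neumann problem
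\[
\bar L\gamma=\dv v-\bar\omega\cdot\nabla f+\gamma\dv\bar u
\]
satisfied by $\gamma=\partial_zf$ then shows that $\gamma\in L^\infty_tL^2$.

The function $\lambda=v-f\bar\omega$ is bounded in a Gevrey-2 space. So for some $\rho'>0$ and all $n\ge1$,
\[
\norm{\nabla\lambda}_{L^2}\le n\norm\lambda_{L^2}+Ce^{-\rho'\sqrt n}.
\]
Moreover $\lambda|_{z=0}=0$, and
\[
\bar L\gamma=\dv\lambda+f\dv\bar\omega+\gamma\dv\bar u,\qquad \bar L\lambda=-v\cdot\nabla\bar u-f\bar L\bar\omega+2\gamma\,\partial_z\bar\omega .
\]
Using $|f|\le\sqrt z\norm\gamma_{L^2_z}$, we find that $y=\norm\gamma_{L^2}+\sqrt n\norm\lambda_{L^2}$ satisfies
\[
y'\le C\sqrt n\,t^{-1/4}y+Ce^{-\rho'\sqrt n},\qquad y(0)=0 .
\]
Thus $y\le C\exp\big((Ct^{3/4}-\rho')\sqrt n\big)$. Letting $n\to\infty$ gives $v=0$ on an interval whose length depends only on $\rho$ and on the norms of $u$ and $\tilde u$. Iteration proves uniqueness on $[0,T]$.
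\end{proof}

In the remaining proofs the datum has the form $(u_{0,1},0)$ when $d=2$. The $L^2$ estimate for the second equation of \eqref{P} then gives $u_2=0$. So the restriction of $u_1$ to each line $x_2=\mathrm{const}$ solves \eqref{P} with $d=1$, and we write only the first component. On such a line we use the change of unknown
\begin{equation}\label{scale}
u_1=\eps e^{-s}\Big(\Phi(\eta)+v\Big(s,\frac{x_1-x_*}\eps-s,\eta\Big)\Big).
\end{equation}
The function $v$ solves \eqref{veq}, and its values on $\mathcal Q$ involve only $|x_1-x_*|\le18S\eps$. All cutoffs below are of Gevrey index less than $\min(\sigma,2)$. We write $\chi_*(x)$ for such a cutoff that equals 1 on $[-1,1]^d$.

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $0<\eps\le1$, $a_j=2^{-j}$ and $S_j=2^{-j}/100$ for $j\ge1$. Choose cutoffs $\chi_j$ with disjoint supports such that $\chi_j=1$ on $[a_j-18S_j,a_j+18S_j]$. Put
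\[
u_{0,1}=\eps\chi_*(x)\Big(\Phi(z)+\sum_{j\ge1}\chi_j(x_1)\,e^{-S_j\sqrt{\xi_j}/32}\re\big(e^{i\xi_j(x_1-a_j)/\eps}\phi_{\xi_j}(z)\big)\Big).
\]
For $\sigma>2$, the $j$-th term has $Y_{\rho,\sigma}$ norm at most
\[
C_j\,\xi_j\exp\big(\rho\br{\xi_j/\eps}^{1/\sigma}-S_j\sqrt{\xi_j}/32\big),
\]
which tends to 0 as $\xi_j\to\infty$. Further normal derivatives and weights cost only a power of $\xi_j$.

Choose $\xi_j\ge\xi_1(S_j,\ell,j)$ so large that the $j$-th term has norm at most $\eps2^{-j}$ for $\rho=j$ and $\sigma=2+1/j$, even with $H^{j+2}_{\ell+j}$ in place of $H^2_\ell$. We can require the same bound in any one prescribed $Y_{\rho,\sigma}$ with $\sigma>2$. Then $u_0$ lies in all the stated spaces, and its norm in the prescribed one is $O(\eps)$.

Let $N_0=N(1,\ell)+3$, and suppose that a solution exists on some $[0,T]$. For large $j$ we have $e^{S_j}-1\le T$. By Sobolev embedding, \eqref{scale} with $x_*=a_j$ (and $x_2=0$ if $d=2$) then defines an element of $\mathcal V(N,j)$ for $S=S_j$. This contradicts Proposition \ref{prop:non}.
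\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The lower bounds follow from Theorem \ref{thm1}. For the upper bounds it suffices to construct data of norm at most $C\eps$.

\smallskip
\noindent\emph{Proof of} (i). Put $S=65\rho_0\eps^{-1/2}$, so that $18S\eps\le1$ for small $\eps$. With $\chi_j$ and $a_j$ as above, take
\[
u_{0,1}=\eps\chi_*(x)\Big(\Phi(z)+\sum_{j\ge1}\chi_j(x_2)\,e^{-S\sqrt{\xi_j}/32}\re\big(e^{i\xi_jx_1/\eps}\phi_{\xi_j}(z)\big)\Big).
\]
Since $S/32>2\rho_0\eps^{-1/2}$, we can choose $\xi_j\ge\xi_1(S,\ell,j)$ so that the $j$-th term has norm at most $\eps2^{-j}$ in $Y_{2\rho_0,2}$. Suppose that a Gevrey solution exists up to the time $e^S-1$. For large $j$, its restriction to $x_2=a_j$ gives an element of $\mathcal V(N(S,\ell),j)$, contrary to Proposition \ref{prop:non}. So the lifespan is at most $e^S$.

\smallskip
\noindent\emph{Proof of} (ii). Take $u_{0,1}=-\eps x_1e^{-|x|^2}\psi(z)$, where $\psi\in C_c^\infty(0,\infty)$ and $\int z\psi>0$. This is compatible with $\int\psi=0$. By uniqueness, $u_1$ is odd in $x_1$. As in \cite{EE}, the function $a=-\partial_{x_1}u_1|_{x=0}$ solves
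\[
\partial_ta=\partial_z^2a+a^2-g\,\partial_za,\qquad g=\int_0^za,\qquad a|_{z=0}=0,\qquad a|_{t=0}=\eps\psi .
\]
We use a polynomially decaying test function, as in \cite{KVW}, and integrate over its scale, as in \cite{IS}.

Let $\beta=z(1+z^2)^{-3/2}$, so that $\beta''=(6z^3-9z)(1+z^2)^{-7/2}$. Expanding the inequality $\int\beta\big(a-\frac z{1+z^2}g\big)^2\ge0$ and integrating by parts, we get
\[
\int\beta a^2\ge\int\frac{2z^3-2z}{(1+z^2)^{7/2}}\,g^2\ge\frac13\int\beta''g^2 .
\]
By scaling, the same inequality holds for $\beta_R=z(1+z^2/R)^{-3/2}$. This function increases with $R$, and it satisfies $\int\beta_R=R$ and $|\beta_R''|\le9\beta_R/R$. With $e_R(t)=\int\beta_Ra^2$ we obtain
\[
\frac d{dt}\int\beta_Ra=\int\beta_R''a+2e_R-\frac12\int\beta_R''g^2\ge-9\sqrt{e_R/R}+\frac12e_R .
\]

There are $R_1,c_2>0$, depending only on $\psi$, such that $\int\beta_R\psi\ge c_2$ for $R\ge R_1$. Let $R\ge R_1$ be less than the lifespan. Put
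\[
I(R)=\int_0^R(1-t/R)^2e_R\,dt,\qquad J(R)=\int_0^R(t/R)^{1/2}(1-t/R)^2e_R\,dt .
\]
Multiply the differential inequality by $(1-t/R)^2$ and integrate over $[0,R]$. Using $|\int\beta_Ra|\le\sqrt{Re_R}$ and then the Cauchy--Schwarz inequality, we find
\[
c_2\eps+\tfrac12I(R)\le\frac{11}{\sqrt R}\int_0^R(1-t/R)\sqrt{e_R}\,dt\le11\sqrt{2J(R)} .
\]
By monotonicity in $R$, the function $Y(R)=\int_0^RJ(r)\,dr/r$ is at most $2I(R)$. Hence
\[
(c_2\eps+Y/4)^2\le242\,R\,Y'(R).
\]
Integration gives $\log(R/R_1)\le968/(c_2\eps)$, which proves (ii).

\smallskip
\noindent\emph{Proof of} (iii). By Proposition \ref{prop:lin}, we can fix $\xi$ such that $\norm{e^{sB_\xi}\phi_\xi}\ge\frac12e^{2s}$ for $s\ge1$. Let $\delta=\exp(-2\rho_0\br{\xi/\eps}^{1/\sigma})$ and
\[
u_{0,1}=\eps\chi_*(x)\big(\Phi(z)+\delta\,x_2\re(e^{i\xi x_1/\eps}\phi_\xi(z))\big).
\]
Let $S=C_3\eps^{-1/\sigma}$. Since $\sigma>1$, we have $18S\eps\le1$ for small $\eps$. Suppose that the solution exists up to the time $e^S-1$, and define $v$ by \eqref{scale} with $x_*=0$.

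On $x_2=0$, Lemma \ref{lem:stab}(i) gives $v=0$ on $\{\varphi<S\}$. In that region $v_1=\partial_{x_2}v|_{x_2=0}$ therefore solves $\partial_sv_1=Bv_1$. So does $v_2=\delta\re(e^{i\xi x}e^{sB_\xi}\phi_\xi)$, with the same datum.

Apply Lemma \ref{lem:car}, with $S/3$ in place of $S$, to a cutoff of $v_1-v_2$. The source and the final value are supported in $\{\varphi\ge S/3\}$, so we may take $\mathcal Y=Ce^{-\tau S/3}$. Letting $\tau\to\infty$ gives $v_1=v_2$ on $\{\varphi<S/3\}$. At $s=S/4$ this set contains a full period in $x$. Hence, at that time,
\[
\norm{\partial_{x_2}u_1}_{L^\infty_xL^2_z}\ge\eps e^{-3s/4}\cdot\tfrac14\delta e^{2s}\ge1,
\]
provided that $C_3$ is large.
\end{proof}

\begin{remark}
The threshold $3/2$ in Theorem \ref{thm1}(ii) cannot be lowered. The proof of Theorem \ref{thm2}(ii) is valid for every $\ell>1/2$. Apply the scaling $u\mapsto r^2u(r^2t,x,rz)$, with $r\le1$, to one of its solutions. The norm of the datum becomes $O(r^{3/2-\ell})$, and the lifespan is multiplied by $r^{-2}$. Thus $T_\sigma(\eps)\le C\eps^{-4/(3-2\ell)}$ when $\ell<3/2$.
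\end{remark}

\end{document}
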